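\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\PP}{1_{\mathbb{P}}}
\newcommand{\Var}{\operatorname{Var}}

\title{Equidistribution along short strings of consecutive primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a real polynomial with an irrational coefficient other than its constant term, and let $p_n$ be the $n$th prime. We prove unconditionally that the sum of $e(f(p))$ has cancellation in almost all intervals of length $(\log X)^A$, where $A$ depends only on the degree of $f$. Earlier results needed intervals whose length is a power of $X$. It follows that $f(p)$ is equidistributed modulo $1$ along almost all strings of $(\log n)^A$ consecutive primes, and that $(f(p_n),n^c)$ is equidistributed modulo $1$ for every $c\in(0,1)$.
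\end{abstract}

\maketitle

\section{Introduction}\label{S1}

Fix a real polynomial
\begin{equation}\label{1.1}
f(t)=\alpha_0+\alpha_1t+\cdots+\alpha_dt^d,
\end{equation}
and call it \emph{irrational} if at least one of $\alpha_1,\ldots,\alpha_d$ is irrational. By theorems of Vinogradov \cite{Vin} and Rhin \cite{Rh}, the values of an irrational polynomial at the primes $p_1<p_2<\cdots$ are equidistributed modulo $1$. This is not true uniformly along all long strings of consecutive primes. Champagne, L\^e, Liu and Wooley \cite{CLLW} found an irrational $\alpha$ for which $(\alpha p_n)$ is not well-distributed, and Alexeev, Putterman, Sawhney, Sellke and Valiant \cite{APSSV} showed that it never is. It remains to ask how long a \emph{typical} string has to be. In terms of intervals, how small may $H$ be if
\begin{equation}\label{1.2}
\sum_{x<p\le x+H}e(f(p))=o\Big(\frac{H}{\log X}\Big),\qquad e(t):=e^{2\pi it},
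\end{equation}
is to hold for almost all $x\le X$?

Matom\"aki, Radziwi{\l}{\l}, Shao, Tao and Ter\"av\"ainen \cite{MRSTT} estimate such sums for $H\ge X^{1/3+\epsilon}$, and they even allow the phase to depend on $x$. For a fixed linear phase, the minor arc estimate of Matom\"aki, Radziwi{\l}{\l} and Tao \cite{MRT19} reaches $H\ge X^{8/33+\epsilon}$. For the M\"obius function one only needs $H\to\infty$ \cite{MRT15,HW}, but the proofs use the small prime factors of a typical integer and say nothing about primes. As far as we know, \eqref{1.2} has been open for $H=X^{\epsilon}$ even when $f(t)=\sqrt2\,t$. The prime number theorem itself is known in almost all intervals only for $H\ge X^{2/15+\epsilon}$, by work of Guth and Maynard \cite{GM}.

We show that a power of $\log X$ is enough. No information is needed about how many primes the intervals contain.

\begin{Thm}\label{T1.1}
For every $d\ge1$ there is a constant $A=A(d)$ such that the following holds for each irrational polynomial $f$ of degree $d$. As $X\to\infty$, uniformly for integers $H$ with $(\log X)^A\le H\le X$,
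\begin{equation}\label{1.3}
\sum_{x\le X}\bigg|\sum_{x<p\le x+H}e(f(p))\bigg|=o\Big(\frac{HX}{\log X}\Big).
\end{equation}
As $N\to\infty$, uniformly for integers $K$ with $(\log N)^A\le K\le N$,
\begin{equation}\label{1.4}
\sum_{n\le N}\bigg|\sum_{i=1}^{K}e(f(p_{n+i}))\bigg|=o(KN).
\end{equation}
\end{Thm}

Applying \eqref{1.4} to the multiples of $f$, and then the Erd\H{o}s--Tur\'an inequality, we see that $f(p_{n+1}),\ldots,f(p_{n+K})$ have discrepancy $o(1)$ modulo $1$ for all but $o(N)$ of the $n\le N$.

A related question is whether $f(p_n)$ is independent of a given function of the index $n$. The function $\pi(x)^c$ is nearly constant only on intervals of length up to about $x^{1-c}$, so the ranges of $H$ quoted above correspond to $c<2/3$ and $c<25/33$. We obtain every $c<1$.

\begin{Thm}\label{T1.2}
Let $f$ be an irrational polynomial and let $0<c<1$. Then the sequence $(f(p_n),n^c)$ is equidistributed in $(\mathbb{R}/\mathbb{Z})^2$.
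\end{Thm}

Both theorems come from the next one, in which the weight is subject to no arithmetic condition.

\begin{Thm}\label{T1.3}
For every $d\ge1$ there is a constant $A_0=A_0(d)$ such that, for each irrational polynomial $f$ of degree $d$,
\[
\sum_{p\le Y}g(p)e(f(p))=o(\pi(Y))\qquad(Y\to\infty),
\]
uniformly over all $g:\mathbb{N}\to\mathbb{C}$ with $|g|\le1$ and $\sum_{k<Y}|g(k+1)-g(k)|\le Y/(\log Y)^{A_0}$.
\end{Thm}

The main step concerns Type II sums. Their mean square over short intervals is a sum over $m,n,m',n'$ with $mn'$ close to $m'n$. This says that the vectors $(m,n)$ and $(m',n')$ lie in a common thin sector, and a change of basis in $\mathrm{SL}_2(\mathbb{Z})$ takes a typical sector into a square of side about $\sqrt H$. On that square Weyl's method applies, whatever the sizes of $m$ and $n$. Bilinear forms on pairs of lattice vectors with small determinant are used in OpenAI's work on shifted primes \cite{OAI}, and changing basis along a Farey dissection is familiar from the Bombieri--Iwaniec method \cite{Hux}. Our passage from a large Type I or Type II sum to rational approximations follows the pattern of Matom\"aki and Shao \cite{MS}.

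\section{Preliminaries}\label{S2}

We set up the average that we shall estimate, record two lemmas about it, and formulate the two propositions on which the theorems rest. Sections \ref{S4} and \ref{S5} contain their proofs.

We write $\PP$ for the indicator function of the primes, $\tau$ for the divisor function, $*$ for Dirichlet convolution, $\|t\|$ for the distance from $t$ to $\mathbb{Z}$, and $t_+=\max(t,0)$. Implied constants may depend on $d$. Throughout, $X$ is large, $1\le H\le X^{1/10}$, and
\[
L:=\log X,\qquad \eta:=H/X,\qquad I(u):=(e^u,e^{u+\eta}].
\]
For an arithmetic function $F$, put
\[
\cN_H(F):=\frac1\eta\int_{\log X}^{\log 2X}\bigg|\sum_{k\in I(u)}F(k)\bigg|\,du .
\]
The intervals $I(u)$ occurring here lie in $(X,3X]$ and have length between $H$ and $3H$. Thus $\cN_H$ is a seminorm, and
\begin{equation}\label{2.1}
\cN_H(F)\le\sum_{X<k\le3X}|F(k)|.
\end{equation}
If $F$ has finite support, the Cauchy--Schwarz inequality gives
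\begin{equation}\label{2.2}
\cN_H(F)^2\le\eta^{-2}V(F),
\end{equation}
where
\begin{equation}\label{2.3}
V(F):=\int_{-\infty}^{\infty}\bigg|\sum_{k\in I(u)}F(k)\bigg|^2du
=\sum_{k,k'}F(k)\overline{F(k')}\,\big(\eta-|\log(k/k')|\big)_+ .
\end{equation}
We also put $\Var(g):=\sum_{X<k<3X}|g(k+1)-g(k)|$.

\begin{Lem}\label{L2.1}
If $|F|\le1$ and $|g|\le1$, then
\[
\bigg|\sum_{X<k\le2X}F(k)g(k)\bigg|\le\cN_H(F)+O\big(H+H\Var(g)\big).
\]
\end{Lem}

\begin{proof}
In the expression
\[
\frac1\eta\int_{\log X}^{\log2X}\sum_{k\in I(u)}F(k)g(k)\,du
\]
each $k$ has a weight in $[0,1]$, and with $O(H)$ exceptions this weight is $1_{(X,2X]}(k)$. Replace $g(k)$ by the value of $g$ at the least integer of $I(u)$. The result is at most $\cN_H(F)$ in absolute value, and the error is at most
\[
\sum_{X<k\le3X}\ \sum_{\max(X,k-3H)<l<k}|g(l+1)-g(l)|\ll H\Var(g).\qedhere
\]
\end{proof}

\begin{Lem}\label{L2.2}
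Let $a$ and $b$ be arithmetic functions supported in bounded intervals $J_1$ and $J_2$, let $\Phi$ be any arithmetic function, and let
\[
\Sigma(u):=\{(m,n)\in\mathbb{N}^2: m\in J_1,\ n\in J_2,\ n/m\in I(u)\}.
\]
Then $V((a*b)\Phi)=\int_{-\infty}^{\infty}\cB(u)\,du$, where
\begin{equation}\label{2.4}
\cB(u):=\sum_{(m,n),(m',n')\in\Sigma(u)}a(m)\overline{b(n)}\cdot\overline{a(m')}b(n')\cdot\Phi(mn')\overline{\Phi(m'n)} .
\end{equation}
If $mn\le12X$ on $J_1\times J_2$, then any two points of $\Sigma(u)$ satisfy
\begin{equation}\label{2.5}
|mn'-m'n|\le12H.
\end{equation}
\end{Lem}

\begin{proof}
Write $k=mn'$ and $k'=m'n$ in \eqref{2.3}. Then $\log(k/k')=\log(n'/m')-\log(n/m)$, so $(\eta-|\log(k/k')|)_+$ is the measure of the set of $u$ for which $I(u)$ contains both $n/m$ and $n'/m'$. This gives \eqref{2.4}. For \eqref{2.5}, use $|k-k'|\le\max(k,k')|\log(k/k')|$.
\end{proof}

The first proposition treats rational phases. It loses no power of $L$, which matters because the denominator may tend to infinity arbitrarily slowly.

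\begin{Prop}\label{P2.3}
Fix $d\ge1$, $C\ge1$ and $\epsilon\in(0,1/100)$, and let $X$ be sufficiently large in terms of them. Let $f_0(t)=(c_1t+\cdots+c_dt^d)/q$, where $q\ge1$ and $c_1,\ldots,c_d$ are integers with $(c_1,\ldots,c_d,q)=1$. If $q^2L^7\le H\le L^C$, then
\[
\cN_H\big(\PP\,e(f_0)\big)\ll\big(\epsilon+\epsilon^{-2}q^{-1/(4d)}\big)\frac XL ,
\]
with an implied constant depending only on $d$.
\end{Prop}

The second says that there is cancellation unless $f$ is very close to a rational phase.

\begin{Prop}\label{P2.4}
For every $d\ge1$ there is a constant $B=B(d)\ge1$ such that the following holds when $X$ is sufficiently large in terms of $d$. Let $f$ be any real polynomial of the form \eqref{1.1}, let $\Delta\ge L$, and let $\Delta^B\le H\le X^{1/10}$. If $\cN_H(\PP\,e(f))\ge X/\Delta$, then there is a positive integer $q\le\Delta^B$ with
\begin{equation}\label{2.6}
\|q\alpha_j\|\le\frac{\Delta^B}{HX^{j-1}}\qquad(1\le j\le d).
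\end{equation}
\end{Prop}

\section{Proof of Theorems 1.1--1.3}\label{S3}

We begin with Theorem \ref{T1.3}. Take $B$ from Proposition \ref{P2.4} and put $A_0=6B+13$. We may suppose that $g$ is constant from $\lfloor Y\rfloor$ onwards, and we may ignore the primes below $Y/(\log Y)^2$. After a dyadic subdivision it is enough to prove that
\begin{equation}\label{3.1}
\sum_{X<p\le2X}g(p)e(f(p))=o(X/L)
\end{equation}
uniformly for $|g|\le1$ and $\Var(g)\le2X/L^{6B+11}$.

Let $H=L^{6B+9}$ and $H_1=L^{4B+7}$. If $\cN_H(\PP\,e(f))<X/L^2$, then Lemma \ref{L2.1} shows that the sum in \eqref{3.1} is $O(X/L^2)$. Otherwise we apply Proposition \ref{P2.4} with $\Delta=L^2$. After cancelling any common factor, we obtain integers $c_1,\ldots,c_d$ and $1\le q\le L^{2B}$ such that
\begin{equation}\label{3.2}
(c_1,\ldots,c_d,q)=1,\qquad\Big|\alpha_j-\frac{c_j}q\Big|\le\frac{L^{2B}}{HX^{j-1}}=\frac1{H_1L^2X^{j-1}}\quad(1\le j\le d).
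\end{equation}
One of these $\alpha_j$ is irrational, so $q\to\infty$ as $X\to\infty$ through the values for which this case occurs.

Let $f_0$ be as in Proposition \ref{P2.3}, and put $g_1=g\,e(f-f_0)$. By \eqref{3.2}, the derivative of $f-f_0$ is $O(1/(H_1L^2))$ on $[X,4X]$. Hence $\Var(g_1)\ll X/(H_1L^2)$. Since $q^2L^7\le H_1$, Lemma \ref{L2.1} and Proposition \ref{P2.3} may be applied with $H_1$ in place of $H$. For any fixed $\epsilon\in(0,1/100)$ and all large $X$, they give
\[
\sum_{X<p\le2X}g(p)e(f(p))=\sum_{X<p\le2X}g_1(p)e(f_0(p))\ll\Big(\epsilon+\epsilon^{-2}q^{-1/(4d)}+\frac1L\Big)\frac XL .
\]
Letting $X\to\infty$ and then $\epsilon\to0$, we obtain \eqref{3.1}, and with it Theorem \ref{T1.3}.

For Theorem \ref{T1.1} take $A=A_0+1$, and let $X,H,N,K$ be as in its statement. Fix a residue class modulo $H$. The intervals $(x,x+H]$, with $x\le X$ in this class, are disjoint. On each of them let $g$ be a constant of modulus $1$ for which $\sum_{x<p\le x+H}g(p)e(f(p))\ge0$, and let $g=0$ elsewhere. The total variation of $g$ is $O(X/H)$. By Theorem \ref{T1.3} with $Y=2X$, this class contributes $o(X/\log X)$ to \eqref{1.3}, uniformly in the class. Summing over the classes proves \eqref{1.3}. To prove \eqref{1.4}, argue in the same way with the intervals $(p_n,p_{n+K}]$, where $n\le N$ lies in a fixed class modulo $K$. The total variation is now $O(N/K)$, and we take $Y=p_{2N}$.

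For Theorem \ref{T1.2} we use Weyl's criterion. We must show that
\[
\sum_{n\le N}e\big(h_1f(p_n)+h_2n^c\big)=o(N)
\]
for every fixed $(h_1,h_2)\in\mathbb{Z}^2\setminus\{(0,0)\}$. When $h_1=0$ this is the classical equidistribution of $n^c$. When $h_1\ne0$, apply Theorem \ref{T1.3} to the irrational polynomial $h_1f$, with $Y=p_N$ and $g(k)=e(h_2\pi(k)^c)$. The variation of $g$ up to $Y$ is $O(|h_2|N^c)$, which is admissible. \qed

\section{Proof of Proposition 2.3}\label{S4}

Put $\kappa=1/(4d)$. All of the saving in $q$ comes from the following lemma.

\begin{Lem}\label{L4.1}
Let $T$ be the matrix with entries $e(f_0(rs))$, where $r$ and $s$ run over the reduced residue classes modulo $q$. Its operator norm satisfies $\|T\|_{\mathrm{op}}\ll\phi(q)q^{-\kappa}$.
\end{Lem}

\begin{proof}
Allowing $s$ to run over all classes does not decrease the norm. Bounding the norm of the resulting Gram matrix by its largest row sum, we get
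\[
\|T\|_{\mathrm{op}}^2\le\max_{(r,q)=1}\ \sum_{\substack{r'\bmod q\\(r',q)=1}}\bigg|\sum_{s\bmod q}e\big(f_0(rs)-f_0(r's)\big)\bigg| .
\]
Let $D$ be the greatest common divisor of $q$ and the numbers $c_j(r^j-r'^j)$, $1\le j\le d$, and let $\beta=1/(9d)$. By Hua's estimate for complete exponential sums \cite[Theorem 7.1]{Vau}, the inner sum is $\ll D(q/D)^{1-1/d+\beta}$. Each prime factor of $D$ fails to divide some $c_j$, so $r^{d!}\equiv r'^{\,d!}\bmod D$. Given $r$ and $D$, there are therefore at most $2(d!)^{\omega(D)}q/D\ll q^{1+\beta}/D$ choices of $r'$, where $\omega(D)$ is the number of primes dividing $D$. Summing over $D\mid q$ gives $\|T\|_{\mathrm{op}}^2\ll q^{2-1/d+3\beta}$. Hence $\|T\|_{\mathrm{op}}\ll q^{1-1/(3d)}\ll\phi(q)q^{-\kappa}$.
\end{proof}

Let $z=X^\epsilon$ and $Z=X^{1/2-\epsilon}$. As $X$ is large, $z$ exceeds both $q$ and $12H$. Let $\rho$ be the indicator function of the integers with no prime factor $\le z$, and let $\omega_Z(n)$ be the number of primes $p\le Z$ dividing $n$. We use a form of Ramar\'e's identity. Let $a$ be the indicator function of the primes in $(z,Z]$, put $b(n)=\rho(n)/(1+\omega_Z(n))$, and define $E$ by
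\begin{equation}\label{4.1}
\PP=\rho-a*b+E .
\end{equation}
We always have $0\le a*b\le\rho$, and $(a*b)(k)=\rho(k)$ if $k$ is squarefree and $\omega_Z(k)\ge1$. So on $(X,3X]$ we have $|E|\le1$, and $E(k)=0$ unless $p^2\mid k$ for some prime $p>z$, or $k=pp'$ for primes with $Z<p\le\sqrt{3X}$. By \eqref{2.1} and the estimates of Chebyshev and Mertens,
\begin{equation}\label{4.2}
\cN_H\big(E\,e(f_0)\big)\ll\frac Xz+\sum_{Z<p\le\sqrt{3X}}\frac X{pL}\ll\frac{\epsilon X}L .
\end{equation}

Next we treat $\rho$. Let $\gamma$ be the mean of $e(f_0(r))$ over the reduced classes $r \bmod q$. The constant vector is an eigenvector of $T$ with eigenvalue $\phi(q)\gamma$, so $\gamma\ll q^{-\kappa}$. The function
\[
\Phi_0(k):=\big(e(f_0(k))-\gamma\big)1_{(k,q)=1}
\]
has period $q$ and mean zero, and $\rho\,e(f_0)=\gamma\rho+\rho\,\Phi_0$. Let $D=X^{1/10}$. The fundamental lemma of the sieve \cite[Lemma 6.3]{IK} provides real weights $\lambda^\pm_l$, bounded by $1$ and supported on $l\le D$, with $\lambda^-*1\le\rho\le\lambda^+*1$ and
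\[
\sum_l\frac{\lambda_l^{\pm}}l=\big(1+O(e^{-1/(10\epsilon)})\big)\prod_{p\le z}\Big(1-\frac1p\Big).
\]
Thus the sum of $\rho$ over $(X,3X]$ is $O(X/(\epsilon L))$, and the sum of $\lambda^+*1-\rho$ is
\[
\ll\frac{e^{-1/(10\epsilon)}X}{\epsilon L}+D\ll\frac{\epsilon X}L .
\]
Writing $F=(\lambda^+*1)\Phi_0\,1_{(X,3X]}$, we deduce from \eqref{2.1} that
\begin{equation}\label{4.3}
\cN_H\big(\rho\,e(f_0)\big)\le\cN_H(F)+O\Big(\big(\epsilon+\epsilon^{-1}q^{-\kappa}\big)\frac XL\Big).
\end{equation}

Put $w(y,h)=(\eta-|\log(1+h/y)|)_+$. Expanding \eqref{2.3} with $k'=k+h$, and then dropping the condition $X<k+h\le3X$, we find that
\[
V(F)=\sum_{\substack{l,l'\le D\\(ll',q)=1}}\lambda^+_l\lambda^+_{l'}\sum_{|h|\le4H}\ \sum_{\substack{X<k\le3X\\ l\mid k,\ l'\mid k+h}}\Phi_0(k)\overline{\Phi_0(k+h)}\,w(k,h)+O(D^2\eta H^2).
\]
The innermost sum is empty unless $(l,l')\mid h$, and in that case $k$ runs over one class modulo $[l,l']$. Split this into $q$ classes modulo $q[l,l']$. Since $w$ is monotone in $y$ and at most $\eta$, the sum equals
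\[
\frac{\Gamma(h)}{[l,l']}\int_X^{3X}w(y,h)\,dy+O(q\eta),\qquad\text{where}\quad\Gamma(h):=\frac1q\sum_{r\bmod q}\Phi_0(r)\overline{\Phi_0(r+h)} .
\]
Now $\Gamma$ is bounded, with period $q$ and mean zero, and $(l,l')$ is coprime to $q$. So the partial sums of $\Gamma$ along the multiples of $(l,l')$ are $O(q)$. For fixed $y$, the function $w(y,h)$ has total variation at most $2\eta$ in $h$. Partial summation gives $\sum_{(l,l')\mid h}\Gamma(h)w(y,h)\ll q\eta$, and therefore
\[
V(F)\ll qH\sum_{l,l'\le D}\frac1{[l,l']}+D^2\eta H(H+q)\ll qHL^3 .
\]
By \eqref{2.2} and the hypothesis on $H$,
\begin{equation}\label{4.4}
\cN_H(F)\ll X(qL^3/H)^{1/2}\le X/L^2 .
\end{equation}

It remains to treat $a*b$. For $M=2^iz<Z$, $i\ge0$, let $a_M$ and $b_M$ be the restrictions of $a$ to $(M,2M]$ and of $b$ to $(X/(2M),3X/M]$, and put $F_M=(a_M*b_M)e(f_0)$. On $(X,3X]$, the function $(a*b)e(f_0)$ is the sum of these $O(L)$ functions. Apply Lemma \ref{L2.2} to $F_M$. For reduced classes $r,s\bmod q$, let $S_u(r,s)$ be the sum of $a(m)b(n)$ over those $(m,n)\in\Sigma(u)$ with $m\equiv r$ and $n\equiv s\bmod q$. These sums are real, and
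\[
\cB(u)=\sum_{r,s,r',s'}S_u(r,s)S_u(r',s')\,e\big(f_0(rs')-f_0(r's)\big).
\]
The matrix of this form, with rows indexed by $(r,s)$ and columns by $(s',r')$, is $T\otimes\overline T$. Hence $|\cB(u)|\le\|T\|_{\mathrm{op}}^2\sum_{r,s}S_u(r,s)^2$. Integrating over $u$ and using \eqref{2.5}, we obtain
\begin{equation}\label{4.5}
V(F_M)\le\|T\|_{\mathrm{op}}^2\,\eta\,\cC,
\end{equation}
where $\cC$ counts the $m,m'$ in the support of $a_M$ and $n,n'$ in the support of $b_M$ for which
\[
m\equiv m'\bmod q,\qquad h:=mn'-m'n\equiv0\bmod q,\qquad|h|\le12H .
\]

The quadruples with $h=0$ number at most $\sum_{k\le6X}\tau(k)^2\ll XL^3$. If $h\ne0$, then the primes $m$ and $m'$ are distinct, because they exceed $12H$. Given $m,m',h$, the solutions are $n=n_0+mt$, $n'=n_0'+m't$, with $t$ in an interval of length $3X/M^2\ge z^2$. For each prime $p\le z$, the condition $p\nmid nn'$ excludes two classes $t\bmod p$ if $p\nmid h$, and one if $p\mid h$. By Brun's sieve \cite[Theorem 2.2]{HR}, the number of permitted $t$ is
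\[
\ll\frac{|h|}{\phi(|h|)}\cdot\frac X{M^2(\epsilon L)^2}.
\]
The sum of $|h|/\phi(|h|)$ over the nonzero multiples of $q$ with $|h|\le12H$ is $O(H/\phi(q))$. By the Brun--Titchmarsh inequality, there are $O(M^2/(\phi(q)\epsilon^2L^2))$ pairs $m,m'$. Since $H\ge q^2L^7$, it follows that
\[
\cC\ll XL^3+\frac{XH}{\phi(q)^2\epsilon^4L^4}\ll\frac{XH}{\phi(q)^2\epsilon^4L^4}.
\]
Together with \eqref{2.2}, \eqref{4.5} and Lemma \ref{L4.1}, this gives $\cN_H(F_M)\ll\epsilon^{-2}q^{-\kappa}X/L^2$. Summing over $M$,
\begin{equation}\label{4.6}
\cN_H\big((a*b)e(f_0)\big)\ll\epsilon^{-2}q^{-\kappa}X/L .
\end{equation}
The proposition follows from \eqref{4.1}--\eqref{4.4} and \eqref{4.6}. \qed

\section{Proof of Proposition 2.4}\label{S5}

\subsection{Auxiliary lemmas}

We need the inverse forms of Weyl's inequality and of Vinogradov's lemma.

\begin{Lem}\label{L5.1}
For each $D\ge1$ there is a constant $C$ with the following property. Let $P(t)=\sum_{i=0}^D\beta_it^i$ be a real polynomial, let $0<\delta<1/2$, and let $N\ge\delta^{-C}$ be an integer. Let $J$ be either $\{1,\ldots,N\}$ or $\{-N,\ldots,N\}$.
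\begin{enumerate}
\item[(i)] If $|\sum_{n\in J}e(P(n))|\ge\delta|J|$, then there is a positive integer $q\le\delta^{-C}$ such that $\|q\beta_i\|\le\delta^{-C}N^{-i}$ for $1\le i\le D$.
\item[(ii)] If $0<\xi\le\delta^C$, and $\|P(n)\|\le\xi$ for at least $\delta|J|$ of the $n\in J$, then there is a positive integer $q\le\delta^{-C}$ such that $\|q\beta_i\|\le\delta^{-C}\xi N^{-i}$ for $0\le i\le D$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $J=\{1,\ldots,N\}$ and $i\ge1$, these are Proposition 4.3 and Lemma 4.5 of Green and Tao \cite{GT}. They expand $P$ in the basis $\binom ti$, and multiplying $q$ by $D!$ gives the statements above. The case $i=0$ of (ii) follows from
\[
\|q\beta_0\|\le q\|P(n)\|+\sum_{i\ge1}N^i\|q\beta_i\|\qquad(n\in J).
\]
If $J=\{-N,\ldots,N\}$, then one of $P(t)$ and $P(-t)$ satisfies the hypothesis on $\{1,\ldots,N\}$ with $\delta/2$ in place of $\delta$, and we enlarge $C$.
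\end{proof}

\begin{Lem}\label{L5.2}
For all $r,D\ge1$ there is a constant $C$ with the following property. Let $P$ be a real polynomial of degree at most $D$ in $r$ variables, let $0<\delta<1/2$, and let $R\ge\delta^{-C}$ be an integer. Suppose that
\[
\bigg|\sum_{|t_1|,\ldots,|t_r|\le R}e\big(P(t_1,\ldots,t_r)\big)\bigg|\ge\delta(2R+1)^r .
\]
If $\beta$ is the coefficient in $P$ of a monomial of total degree $i\ge1$, then $\|q\beta\|\le\delta^{-C}R^{-i}$ for some positive integer $q\le\delta^{-C}$.
\end{Lem}

\begin{proof}
Let the monomial be $t_1^{i_1}\cdots t_r^{i_r}$, where without loss of generality $i_1\ge1$. Let $P_l(t_{l+1},\ldots,t_r)$ be the coefficient of $t_1^{i_1}\cdots t_l^{i_l}$ in $P$. We claim that, for $1\le l\le r$, there is a positive integer $q_l\le\delta^{-O(1)}$ such that
\begin{equation}\label{5.1}
\|q_lP_l(t_{l+1},\ldots,t_r)\|\le\delta^{-O(1)}R^{-i_1-\cdots-i_l}
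\end{equation}
for a proportion at least $\delta^{O(1)}$ of the points $(t_{l+1},\ldots,t_r)$. Here the exponents $O(1)$ depend only on $r$ and $D$. The case $l=r$ is the lemma.

For a proportion at least $\delta/2$ of the points $(t_2,\ldots,t_r)$, the sum over $t_1$ has modulus at least $\delta(2R+1)/2$. Lemma \ref{L5.1}(i) gives a denominator for each of these points, and choosing the most frequent one proves the claim for $l=1$. Now assume it for some $l<r$. For a proportion $\delta^{O(1)}$ of the points $(t_{l+2},\ldots,t_r)$, the inequality \eqref{5.1} holds for a proportion $\delta^{O(1)}$ of the values of $t_{l+1}$. Its right side is at most $\delta^{-O(1)}/R$, so Lemma \ref{L5.1}(ii) applies in the variable $t_{l+1}$ if $C$ is large. Choosing the most frequent denominator again gives the claim for $l+1$.
\end{proof}

For the rest of this section, $f$, $\Delta$ and $H$ are as in Proposition \ref{P2.4}, and $B$ is sufficiently large in terms of $d$. We write $Y\lesssim Y'$, or $Y'\gtrsim Y$, if $Y\le\Delta^{O(1)}Y'$, with an exponent that depends on $d$ but not on $B$. This notation absorbs constants and powers of $L$. It will be enough to show that
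\begin{equation}\label{5.2}
\text{for each $1\le j\le d$ there is an integer $1\le q_j\lesssim1$ with }\ \|q_j\alpha_j\|\lesssim\frac1{HX^{j-1}},
\end{equation}
since $q=q_1\cdots q_d$ then satisfies \eqref{2.6}. Put $U=H^{2/3}$.

\begin{Lem}\label{L5.3}
Let $G_m(k)=1_{m\mid k}\,e(f(k))$. If $\sum_{m\le U}\cN_H(G_m)\gtrsim X$, then \eqref{5.2} holds.
\end{Lem}

\begin{proof}
We have $\cN_H(G_m)\ll X/m$. So there is some $M\in[1,U]$ such that $\cN_H(G_m)\gtrsim X/M$ for $\gtrsim M$ integers $m\in[M,2M)$. Fix such an $m$. The sum of $G_m$ over $I(u)$ has the form
\[
\sum_{l=1}^{N}e\big(f(mn+ml)\big),\qquad n=\lfloor e^u/m\rfloor,\qquad N\asymp H/M\ge H^{1/3}.
\]
Its modulus is $\gtrsim N$ for a set of $u\in[\log X,\log 2X]$ of measure $\gtrsim1$. Each value of $n$ arises from a set of $u$ of measure $O(M/X)$, so $\gtrsim X/M$ values of $n\le2X/m$ occur. Apply Lemma \ref{L5.1}(i) to the coefficient of $l$, and choose the most frequent denominator. We obtain $1\le q\lesssim1$ such that
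\[
\bigg\|q\sum_{j=1}^dj\alpha_jm^jn^{j-1}\bigg\|\lesssim\frac MH
\]
for $\gtrsim X/M$ positive integers $n\le2X/m$. Since $M/H\le H^{-1/3}$, Lemma \ref{L5.1}(ii) applies in the variable $n$. It gives $1\le q'\lesssim1$ with
\begin{equation}\label{5.3}
\|q'j\alpha_jm^j\|\lesssim\frac MH\Big(\frac XM\Big)^{1-j}=\frac{M^j}{HX^{j-1}}\qquad(1\le j\le d).
\end{equation}
One value of $q'$ serves for $\gtrsim M$ values of $m$. If $M$ exceeds a suitable fixed power of $\Delta$, then Lemma \ref{L5.1}(ii) applies to \eqref{5.3} in the variable $m$ and gives \eqref{5.2}. If not, then $M\lesssim1$ and we may take $q_j=q'jm^j$.
\end{proof}

\begin{Lem}\label{L5.4}
Let $M,N\ge U$ and $X/4\le MN\le3X$. Let $a$ and $b$ be bounded by $1$ and supported on $(M,2M]$ and $(N,2N]$ respectively. If $\cN_H((a*b)e(f))\gtrsim X$, then \eqref{5.2} holds.
\end{Lem}

\begin{proof}
By symmetry we may assume that $M\le N$. Apply Lemma \ref{L2.2} with $\Phi=e(f)$. By \eqref{2.2},
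\begin{equation}\label{5.4}
\int_{-\infty}^{\infty}|\cB(u)|\,du\gtrsim\eta^2X^2=H^2 .
\end{equation}
The set $\Sigma(u)$ is empty unless
\begin{equation}\label{5.5}
N/(3M)<e^u<2N/M,
\end{equation}
and from now on we consider only such $u$. They form an interval of length $\log6$.

We first bound $|\Sigma(u)|$. This set consists of the integer points of a convex region of area at most $2MN\eta\le6H$. If the points are not collinear, Pick's theorem gives $|\Sigma(u)|\le12H+2$. If they lie on a line that misses the origin, then for fixed $(m,n)$ the point $(m',n')$ is determined by $mn'-m'n$, so $|\Sigma(u)|\le24H+1$ by \eqref{2.5}. In the remaining case $mn'=m'n$ in every term of \eqref{2.4}. The $u$ of this last kind contribute at most
\[
\eta\sum_{k\le12X}\tau(k)^2\ll HL^3
\]
to \eqref{5.4}, which is negligible because $H\ge\Delta^B$. For all other $u$ we have $\cB(u)\ll H^2$. Hence there is a set $\mathcal U$ of measure $\gtrsim1$ on which $|\cB(u)|\gtrsim H^2$.

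Next we choose coordinates. Let $Q=\lfloor M/\sqrt H\rfloor$, so that $Q\ge3$. For each $u$, let
\[
\frac{r_1}{s_1}\le e^u<\frac{r_2}{s_2}
\]
be consecutive reduced fractions with denominators at most $Q$. Then $s_1r_2-s_2r_1=1$ and $s_1+s_2>Q$, and $r_1\ge1$ because $e^u>1/3$. One such Farey interval corresponds to a set of $u$ of measure $O(M/(Ns_1s_2))$. The pair $(s_1,s_2)$ determines the Farey interval up to translation by an integer, so it belongs to $O(N/M)$ of the Farey intervals that meet the range \eqref{5.5}. Consequently, for $0<\sigma\le1/2$, the $u$ with $\min(s_1,s_2)\le\sigma Q$ have measure
\[
\ll\sum_{s\le\sigma Q}\ \sum_{Q-s<s'\le Q}\frac1{ss'}\ll\sigma .
\]
Choose $\sigma\gtrsim1$ so that they make up at most half of $\mathcal U$, and remove them from $\mathcal U$. Every remaining Farey interval corresponds to a set of $u$ of measure $\lesssim M/(NQ^2)\ll H/X$. So the points of $\mathcal U$ give rise to $\gtrsim X/H$ distinct quadruples $(r_1,s_1,r_2,s_2)$.

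Fix one of these quadruples and a corresponding $u\in\mathcal U$. Every $(m,n)\in\Sigma(u)$ can be written as
\[
(m,n)=x(s_1,r_1)+y(s_2,r_2),\qquad x=r_2m-s_2n,\quad y=s_1n-r_1m .
\]
We have $|n-e^um|\le2N\eta\le6H/M$, and $|s_ie^u-r_i|\le1/(\sigma Q)$ for $i=1,2$. Therefore
\[
|x|,|y|\le\frac{2M}{\sigma Q}+\frac{6QH}M\le R
\]
for an integer $R$ with $\sqrt H\le R\lesssim\sqrt H$. Let $\mathcal R=\{-R,\ldots,R\}^2$. In the new coordinates \eqref{2.4} becomes
\[
\cB(u)=\sum_{v,v'\in\mathcal R}W(v)\overline{W(v')}\,e(\psi(v,v')),
\]
where $|W|\le1$, the condition $(m,n)\in\Sigma(u)$ is included in $W$, and for $v=(x,y)$, $v'=(x',y')$,
\[
\psi(v,v')=f\big((s_1x+s_2y)(r_1x'+r_2y')\big)-f\big((s_1x'+s_2y')(r_1x+r_2y)\big).
\]
Two applications of the Cauchy--Schwarz inequality remove $W$ and give
\begin{equation}\label{5.6}
\sum_{v_1,v_2,v_1',v_2'\in\mathcal R}e\big(\psi(v_1,v_1')-\psi(v_2,v_1')-\psi(v_1,v_2')+\psi(v_2,v_2')\big)\ge\frac{|\cB(u)|^4}{|\mathcal R|^4}\gtrsim R^8 .
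\end{equation}

The phase in \eqref{5.6} is a polynomial of degree at most $2d$ in eight variables. Write $v_1=(x_1,y_1)$ and $v_1'=(x_1',y_1')$, and fix $j\in\{1,\ldots,d\}$. The monomial $(x_1y_1')^j$ occurs only in $\psi(v_1,v_1')$. Setting $y_1=x_1'=0$, we see that its coefficient is
\[
\alpha_j\big((s_1r_2)^j-(s_2r_1)^j\big)=\alpha_j\big((k+1)^j-k^j\big),\qquad k:=s_2r_1 .
\]
By Lemma \ref{L5.2}, there is an integer $1\le q\lesssim1$ such that
\begin{equation}\label{5.7}
\big\|q\alpha_j\big((k+1)^j-k^j\big)\big\|\lesssim R^{-2j}\le H^{-j}.
\end{equation}

Finally we vary the quadruple. One value of $q$ serves for $\gtrsim X/H$ quadruples. For each of them $1\le k\le2Q^2N/M\le6X/H$. A given $k$ arises from at most $\tau(k)\tau(k+1)$ quadruples, and
\[
\sum_{k\le6X/H}\tau(k)^2\tau(k+1)^2\le\sum_{k\le7X/H}\tau(k)^4\ll L^{15}X/H .
\]
By the Cauchy--Schwarz inequality, \eqref{5.7} therefore holds for $\gtrsim X/H$ distinct positive integers $k\le6X/H$. The coefficient of $k^{j-1}$ in \eqref{5.7} is $qj\alpha_j$. So Lemma \ref{L5.1}(ii) gives $1\le q'\lesssim1$ with
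\[
\|q'qj\alpha_j\|\lesssim H^{-j}\Big(\frac XH\Big)^{1-j}=\frac1{HX^{j-1}},
\]
which is \eqref{5.2}.
\end{proof}

\subsection{The proof of Proposition 2.4}

Suppose that $\cN_H(\PP\,e(f))\ge X/\Delta$. On $I(u)$ we have $\log k=u+O(\eta)$, where $u\ge L$, and the higher prime powers contribute $O(X^{1/2})$ to $\sum_{k\le3X}\Lambda(k)$. Hence
\[
\cN_H\big(\Lambda\,e(f)\big)\ge L\,\cN_H\big(\PP\,e(f)\big)-O(H+X^{1/2})\ge X/\Delta .
\]
Let the subscripts $\le U$ and $>U$ denote restriction to those ranges, and put $\nu=\mu_{\le U}*\Lambda_{\le U}$. This function is supported on $[1,U^2]$ and bounded by $L$. On $(X,3X]$, Vaughan's identity \cite[Section 13.4]{IK} reads
\begin{equation}\label{5.8}
\Lambda=\mu_{\le U}*\log-\;\nu_{\le U}*1-\nu_{>U}*1+\Lambda_{>U}*(\mu_{>U}*1).
\end{equation}
One of the four terms, multiplied by $e(f)$, has $\cN_H\ge X/(4\Delta)$.

If $mn\in I(u)$ then $\log n=u-\log m+O(\eta)$. So the first two terms of \eqref{5.8} contribute
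\[
\ll L\sum_{m\le U}\cN_H(G_m)+HL .
\]
If one of them is the large term, then \eqref{5.2} follows from Lemma \ref{L5.3}.

In the last two terms both variables of the convolution exceed $U$; for the third term this is because $X/U^2>U$. On $(X,3X]$, each of these terms is thus a sum of $O(L)$ convolutions $a*b$, with supports as in Lemma \ref{L5.4}, where $|a|\le2L$ and $|b|\le\tau$. If one of the two is the large term, then one of the convolutions satisfies $\cN_H((a*b)e(f))\gg X/\Delta^2$. By \eqref{2.1}, setting $b(n)=0$ whenever $\tau(n)>\Delta^7$ changes this quantity by
\[
\ll LM\Delta^{-7}\sum_{n\le2N}\tau(n)^2\ll XL^4\Delta^{-7}\le X/\Delta^3 .
\]
After this change, Lemma \ref{L5.4} applies to $a/(2L)$ and $b/\Delta^7$. So \eqref{5.2} holds in every case, and the proposition is proved. \qed

\section{A power saving}\label{S6}

Theorem \ref{T1.1} can be made quantitative under a Diophantine condition. Suppose that for some $j\ge1$ and some $\lambda\ge1$ we have $\|q\alpha_j\|\gg_f q^{-\lambda}$ for all $q\ge1$. This holds, for example, if $\alpha_j$ is algebraic and irrational. Put $\theta=1/(2B(\lambda+1))$. Then
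\begin{equation}\label{6.1}
\sum_{X\le x\le2X-H}\bigg|\sum_{x<p\le x+H}e(f(p))\bigg|\ll_f XH^{1-\theta/2}
\end{equation}
for all integers $H$ with $L^{2/\theta}\le H\le X^{1/5}$.

To prove this, let $H_0=H^{1/2}$ and $\Delta=H_0^{\theta}$, so that $\Delta\ge L$ and $\Delta^B\le H_0\le X^{1/10}$. If \eqref{2.6} held with $H_0$ in place of $H$, for some $q\le\Delta^B$, we would have
\[
H_0\ll_f\Delta^{B(\lambda+1)}=H_0^{1/2},
\]
which is false for large $X$. Proposition \ref{P2.4} therefore gives $\cN_{H_0}(\PP\,e(f))<XH^{-\theta/2}$. Restrict $x$ in \eqref{6.1} to a class modulo $H$, and choose $g$ as in the proof of \eqref{1.3}, so that $\Var(g)\ll X/H$. By Lemma \ref{L2.1}, with $H_0$ in place of $H$, this class contributes $O(XH^{-\theta/2}+XH^{-1/2})$. Summing over the classes gives \eqref{6.1}.

\section{Concluding remarks}\label{S7}

The range in \eqref{1.3} is best possible apart from the value of $A$. If $H=o(\log X)$, Brun's sieve shows that almost all primes up to $X$ have no other prime within distance $H$, and the left side of \eqref{1.3} is then asymptotic to $HX/\log X$. We expect that $H/\log X\to\infty$ suffices in \eqref{1.3}, and $K\to\infty$ in \eqref{1.4}, but our argument does not prove either statement.

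Two neighbouring questions are also left open. We do not obtain the equidistribution of $(f(p_n),\beta n)$ for a fixed irrational $\beta$, because $e(\beta\pi(k))$ has variation of order $Y/\log Y$ up to $Y$, which is too large for Theorem \ref{T1.3}. Nor do we obtain anything for a fixed rational polynomial, since the saving in Proposition \ref{P2.3} requires $q\to\infty$. That case concerns the distribution of the primes in very short intervals among the residue classes of a fixed modulus.

\begin{thebibliography}{99}

\bibitem{APSSV}
B. Alexeev, M. Putterman, M. Sawhney, M. Sellke and G. Valiant,
`Short proofs in combinatorics and number theory',
Preprint, 2026, arXiv:2603.29961.

\bibitem{CLLW}
J. Champagne, T. H. L\^e, Y.-R. Liu and T. D. Wooley,
`Well-distribution modulo one and the primes',
Preprint, 2024, arXiv:2406.19491.

\bibitem{GT}
B. Green and T. Tao,
`The quantitative behaviour of polynomial orbits on nilmanifolds',
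{\em Ann. of Math. (2)} {\bf 175} (2012), 465--540.

\bibitem{GM}
L. Guth and J. Maynard,
`New large value estimates for Dirichlet polynomials',
Preprint, 2024, arXiv:2405.20552.

\bibitem{HR}
H. Halberstam and H.-E. Richert,
{\em Sieve methods} (Academic Press, London, 1974).

\bibitem{HW}
X. He and Z. Wang,
`M\"obius disjointness for nilsequences along short intervals',
{\em Trans. Amer. Math. Soc.} {\bf 374} (2021), 3881--3917.

\bibitem{Hux}
M. N. Huxley,
{\em Area, lattice points, and exponential sums} (Oxford University Press, Oxford, 1996).

\bibitem{IK}
H. Iwaniec and E. Kowalski,
{\em Analytic number theory} (American Mathematical Society, Providence, RI, 2004).

\bibitem{MRSTT}
K. Matom\"aki, M. Radziwi{\l}{\l}, X. Shao, T. Tao and J. Ter\"av\"ainen,
`Higher uniformity of arithmetic functions in short intervals II. Almost all intervals',
Preprint, 2024, arXiv:2411.05770.

\bibitem{MRT15}
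K. Matom\"aki, M. Radziwi{\l}{\l} and T. Tao,
`An averaged form of Chowla's conjecture',
{\em Algebra Number Theory} {\bf 9} (2015), 2167--2196.

\bibitem{MRT19}
K. Matom\"aki, M. Radziwi{\l}{\l} and T. Tao,
`Correlations of the von Mangoldt and higher divisor functions I. Long shift ranges',
{\em Proc. London Math. Soc. (3)} {\bf 118} (2019), 284--350.

\bibitem{MS}
K. Matom\"aki and X. Shao,
`Discorrelation between primes in short intervals and polynomial phases',
{\em Int. Math. Res. Not. IMRN} (2021), 12330--12355.

\bibitem{OAI}
OpenAI,
`The Poisson--Dirichlet law for prime predecessors',
Preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{Rh}
G. Rhin,
`Sur la r\'epartition modulo $1$ des suites $f(p)$',
{\em Acta Arith.} {\bf 23} (1973), 217--248.

\bibitem{Vau}
R. C. Vaughan,
{\em The Hardy--Littlewood method}, 2nd edn (Cambridge University Press, Cambridge, 1997).

\bibitem{Vin}
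I. M. Vinogradov,
{\em The method of trigonometrical sums in the theory of numbers} (Interscience, London, 1954).

\end{thebibliography}

\end{document}
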